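# Quantitative recurrence and strong Borel–Cantelli laws for hyperbolic measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Barreira and Saussol: for every ergodic hyperbolic measure of a $C^{1+\alpha}$ diffeomorphism, the recurrence rate equals the dimension. For every ergodic hyperbolic SRB measure, and every ergodic hyperbolic Hölder equilibrium state of positive entropy, we prove the strong Borel–Cantelli law for shrinking targets at almost every centre, the corresponding law for recurrence, and the Poisson law. The radii may decrease at any speed, and no rate of mixing is assumed. We also show that every ergodic measure of positive entropy has thin annuli at all small radii.

## 1. Introduction

Throughout, $M$ is a closed Riemannian manifold, $B(p,r)$ is a closed ball, $f:M\to M$ preserves a Borel probability $\mu$, and
$$m_p(r)=\mu(B(p,r)),\qquad R_r(x)=\inf\{n\ge1: d(f^nx,x)\le r\}.$$
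Suppose $f$ is a $C^{1+\alpha}$ diffeomorphism, $0<\alpha\le1$, and $\mu$ is ergodic. Then $\mu$ is *hyperbolic* if it has no zero Lyapunov exponent. It is *SRB* if it has a positive exponent and absolutely continuous conditional measures on unstable manifolds.

A *schedule* is a nonincreasing sequence $r_n>0$ tending to zero. Put
$$S_N(p,x)=\#\{1\le n\le N: f^nx\in B(p,r_n)\},\qquad E_N(p)=\sum_{n\le N}m_p(r_n).$$
We say that *the strong law holds at $(p,x)$* if either both sequences are bounded, or $E_N(p)\to\infty$ and $S_N(p,x)/E_N(p)\to1$.

### 1.1. Previous results

*Recurrence rates.* Following Boshernitzan [Bo] and Ornstein and Weiss [OW], Barreira and Saussol [BS] showed that the growth exponent of $R_r$ is at most the pointwise dimension. They proved equality for Hölder equilibrium states on locally maximal hyperbolic sets, and conjectured it for all ergodic hyperbolic measures; see also [V]. Equality is known for interval maps with positive entropy [STV], and under superpolynomial mixing [Sau].

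*Shrinking targets.* Strong laws are known for classes of uniformly and partially hyperbolic systems [CK, Do], and for some nonuniformly expanding interval maps [Ki, GNO]. For nonuniformly hyperbolic systems, Haydn, Nicol, Persson and Vaienti [HNPV] assume a bound on the measure of annuli. They treat $m_p(r_n)\ge n^{-\gamma}$, $\gamma<1$, under sufficiently fast polynomial mixing, and reach $1/n$ under exponential mixing and a short-return hypothesis. The strong laws for recurrence, where $p=x$, use exponential mixing. They are due to He [He], Persson, Rodriguez Sponheimer, Huang–Li–Velani and others; see the account in [RS].

Slow mixing is a real obstacle. Wang [W] determined, for regularly varying schedules, exactly when the strong law holds at the neutral point of an intermittent map. It can fail even when $S_N/E_N\to1$ in $L^1$, because single excursions contribute more visits than the expected total.

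*Poisson laws.* These are known for Young towers with exponential or polynomial tails, under geometric hypotheses [CC, HW, PS, SB]. Inducing gives results without mixing rates for interval maps and certain billiards [BSTV, BT, BuSu]. Pawelec, Urbański and Zdunik [PUZ] proved the required annulus bound at all small radii for conformal systems, and along a large set of radii in general.

### 1.2. New results

In Theorems A–C, $f$ is any $C^{1+\alpha}$ diffeomorphism of $M$, in any dimension.

**Theorem A (the Barreira–Saussol conjecture).** *If $\mu$ is ergodic and hyperbolic, then for $\mu$-a.e. $x$,*
$$\lim_{r\to0}\frac{\log R_r(x)}{-\log r}=\dim_H\mu .$$

**Theorem B.** *Let $\mu$ be an ergodic hyperbolic measure of positive entropy. Suppose that it is SRB, or an equilibrium state of a Hölder potential. Then:*

1. *For every schedule, the strong law holds at $\mu\times\mu$-a.e. $(p,x)$.*
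2. *For every schedule, the strong law holds at $(x,x)$ for $\mu$-a.e. $x$.*
3. *Almost every $p$ has the following property: for every schedule with $E_N(p)\to\infty$, we have $\liminf S_N(p,x)/E_N(p)=1$ for $\mu$-a.e. $x$.*
4. *For $\mu$-a.e. $p$, and $x$ distributed according to $\mu$, the point process $\sum_{n\ge1}\mathbf 1_{B(p,r)}(f^nx)\,\delta_{n\,m_p(r)}$ converges in law, as $r\to0$, to the Poisson process of rate one.*

The null sets in parts 1 and 2 may depend on the schedule. On a surface, positive entropy implies hyperbolicity. So Theorem B covers all ergodic SRB measures and all ergodic measures of maximal entropy of a surface diffeomorphism, whenever their entropy is positive.

**Corollary (a Khintchine law for recurrence).** *Let $f$ be a volume-preserving $C^{1+\alpha}$ diffeomorphism, and fix a schedule. For Lebesgue-a.e. $x$ with nonzero Lyapunov exponents,*
$$d(f^nx,x)\le r_n\ \text{ infinitely often}\iff\sum_n r_n^{\dim M}=\infty .$$

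The annulus bound turns out to be automatic.

**Theorem C.** *Let $\mu$ be ergodic with $h_\mu(f)>0$. There is $\kappa\ge2$ such that, for $\mu$-a.e. $p$,*
$$\liminf_{r\to0}\frac{\log m_p(r)}{\log r}>0,\qquad \lim_{r\to0}\frac{m_p(r+r^\kappa)}{m_p(r-r^\kappa)}=1.\tag{G}$$

Theorem B follows from Theorem C and a result about towers in the spirit of Young [Y]. Let $f$ now be any Borel map preserving $\mu$. A *tower model* consists of a shift-invariant probability $\mathbb P$ on $\Omega=\mathcal A^{\mathbb Z}$ with $\mathcal A$ countable, a positive integer function $\tau$ of $\omega_0$, and a Borel map $X:\Omega\to M$. We write $\sigma$ for the shift and
$$\nu_\omega=\sum_{0\le \ell<\tau(\omega)}\delta_{f^\ell X(\omega)}$$
for the *excursion* of $\omega$. After discarding an invariant null set, we require the following for some $C_0>0$ and $0<\theta<1$.

- **(T1)** $\bar\tau=\mathbb E\tau<\infty$, $\ X(\sigma\omega)=f^{\tau(\omega)}X(\omega)$, and $\mathbb E\nu_\omega=\bar\tau\mu$.
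- **(T2)** If $\omega,\omega'$ agree on $[-k,k]$, then $d(f^\ell X(\omega),f^\ell X(\omega'))\le C_0\theta^k$ for $0\le\ell<\tau(\omega)$.
- **(T3)** If $A$ depends on coordinates $\le0$ and $A'$ on coordinates $\ge g\ge1$, then $|\mathbb P(A\cap A')-\mathbb P(A)\mathbb P(A')|\le C_0\theta^g\,\mathbb P(A)\mathbb P(A')$.

Nothing beyond integrability is assumed about $\tau$. Thus $f$ may mix arbitrarily slowly, or not at all.

**Theorem D.** *If $(f,\mu)$ has a tower model and (G) holds almost everywhere for some $\kappa\ge 2$, then all four conclusions of Theorem B hold.*

Condition (G) holds for every absolutely continuous measure. The Liverani–Saussol–Vaienti maps with parameter in $(0,1)$ have tower models, given by first return to $[1/2,1]$. Hence, by [Ki, W], the exceptional set of centres in Theorem D can be nonempty. The theorem shows that, for each schedule, the failure found in [W] is confined to a null set of centres, however long the excursions are.

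We use Besicovitch's differentiation theorem freely. It gives $m_p(r)\ge c(p)r^{\dim M}$ for a.e. $p$ and small $r$, with $c(p)>0$. It also gives the following.

**(D)** If $\nu_1\ge\nu_2\ge\cdots$ are finite measures, absolutely continuous with respect to $\mu$, and $\nu_j(M)\to0$, then $\lim_j\lim_{r\to0}\nu_j(B(p,r))/m_p(r)=0$ for $\mu$-a.e. $p$.

## 2. Proof of Theorem A

We condition on the itinerary of $x$ after a time of order $\log n$. This almost determines $f^nx$, but reveals little about the position of $x$. Conditioning on a half-infinite itinerary is borrowed from the information-theoretic approach to return times of words [Ko].

By [BPS], $\log m_x(r)/\log r\to D=\dim_H\mu$ almost everywhere. By [BS], the upper limit in Theorem A is at most $D$. So we may assume $D>0$.

For a partition $\mathcal P$, write $\mathcal P_a^b=\bigvee_{i=a}^bf^{-i}\mathcal P$. There are a countable partition $\mathcal P$ of finite entropy and $\chi>0$ such that, for a.e. $x$,
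$$\operatorname{diam}\mathcal P_{-k}^k(x)\le e^{-\chi k}\ \text{ for large }k,\qquad -\frac1{2k}\log\mu(\mathcal P_{-k}^k(x))\to h_\mu(f).\tag{2.1}$$
This is the partition of [LY]; see [BPS, §4, (5) and (12)].

*Step 1.* Let $\mu_x^k$ be the conditional measure on $\mathcal P_{k+1}^\infty(x)$. Let $I$ be the conditional information function of $\mathcal P$ given $\mathcal P_1^\infty$. Since $\mathcal P$ generates, $\int I\,d\mu=h_\mu(f)$. The chain rule gives
$$-\log\mu_x^k(\mathcal P_{-k}^k(x))=\sum_{|i|\le k}I(f^ix).$$
By Birkhoff's theorem and (2.1), for a.e. $x$,
$$\mu_x^k(\mathcal P_{-k}^k(x))=e^{o(k)}\mu(\mathcal P_{-k}^k(x)).\tag{2.2}$$

*Step 2.* Put $q=\lfloor n/2\rfloor$. For a.e. $x$ and all large $n$,
$$\operatorname{diam}\mathcal P_{-q}^{q}(f^nx)\le e^{-\chi n/3}.\tag{2.3}$$
Indeed, take a set $\Gamma$ of positive measure on which the first bound in (2.1) holds from a fixed $k$ onwards. By Birkhoff's theorem there is $0\le j=o(n)$ with $f^{n-j}x\in\Gamma$. The set in (2.3) is contained in $f^j\big(\mathcal P_{-(q-j)}^{q-j}(f^{n-j}x)\big)$. Its diameter is therefore at most $\|Df\|_\infty^je^{-\chi(q-j)}$.

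*Step 3.* Fix $\beta>1/D$ and $\varepsilon>0$. Put $r=n^{-\beta}$ and $k=\lceil\beta\chi^{-1}\log n\rceil$. Let $G_n$ be the set of $x$ such that

- $\mathcal P_{-k}^k(x)$ and $\mathcal P_{-q}^q(f^nx)$ have diameter at most $r$;
- $\mu_x^k(\mathcal P_{-k}^k(x))\le n^\varepsilon\mu(\mathcal P_{-k}^k(x))$;
- $m_x(4r)\le n^{\varepsilon}r^{D}$.

Almost every $x$ lies in $G_n$ for all large $n$. Let $Z_n=\{x\in G_n:d(f^nx,x)\le r\}$, and take $n$ so large that $n-q>k$.

Suppose $x,y\in Z_n$ lie in one atom of $\mathcal P_{k+1}^\infty$. Then $f^ny\in\mathcal P_{-q}^q(f^nx)$, so
$$d(x,y)\le d(x,f^nx)+d(f^nx,f^ny)+d(f^ny,y)\le3r.$$
Hence $Z_n\cap\mathcal P_{k+1}^\infty(x)$ is covered by atoms $C$ of $\mathcal P_{-k}^k$ that lie in $B(x,4r)$ and satisfy $\mu_x^k(C)\le n^\varepsilon\mu(C)$. Summing over these atoms gives $\mu_x^k(Z_n)\le n^{2\varepsilon-\beta D}$. Integrating gives the same bound for $\mu(Z_n)$, which is summable when $\varepsilon$ is small.

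Thus, for a.e. $x$, we have $d(f^nx,x)>n^{-\beta}$ for all large $n$. Since $D>0$, almost no point is periodic, so $R_r(x)\to\infty$. It follows that $R_r(x)>r^{-1/\beta}$ for all small $r$. Let $\beta\downarrow1/D$. ∎

## 3. Proof of Theorem C

The Bowen ball of length $n$ and radius $\varepsilon$ at $p$ contains $B(p,\varepsilon\|Df\|_\infty^{-n})$. So the first half of (G) follows from the Brin–Katok formula [BK].

For the second half, we construct a field $V$ of directions in which $\mu$ spreads. We show that $\mu$ gives little mass to neighbourhoods of hypersurfaces transverse to $V$. Then we show that spheres with a typical centre are mostly transverse to $V$.

By [LS, LY], with [Br] for the $C^{1+\alpha}$ case, there is a measurable partition $\xi$ subordinate to unstable manifolds such that:

- the partitions $\xi_n=f^{-n}\xi$ increase with $n$;
- $\operatorname{diam}f^{-n}(\xi(y))\le C(y)e^{-\lambda_0n}$, with $\lambda_0>0$ and $C$ measurable and finite;
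- $H_\mu(\xi_1\mid\xi)=h_\mu(f)\in(0,\infty)$.

Let $\mu_y$ be the conditional measure on $\xi(y)$, and let $S(y)$ be its compact support. The conditional measure on $\xi_n(y)$ is $f^{-n}_*\mu_{f^ny}$, and it is a normalized restriction of $\mu_y$. In particular $S(fy)\subset fS(y)$. By Poincaré recurrence, $\operatorname{diam}\xi_n(y)\to0$ almost everywhere.

### 3.1. The field $V$

Define
$$\lambda(y)=-\limsup_{n\to\infty}\frac1n\log\max_{z\in S(y)}d(f^{-n}z,f^{-n}y)\ge\lambda_0 .$$
Since $\lambda(fy)\ge\lambda(y)$, this is almost everywhere a constant $\lambda$. The constant is finite, because $f$ is Lipschitz and $S(y)\ne\{y\}$ with positive probability. Choose $0<c<\alpha\lambda$ so that $(\lambda,\lambda+c]$ contains no Lyapunov exponent.

Write $E^\chi$ for the Oseledets space of exponent $\chi$, or $\{0\}$ if $\chi$ is not an exponent. For $z\in S(y)$ and large $n$, put $v_n=\exp_{f^{-n}y}^{-1}(f^{-n}z)$. The next lemma is a first-order form of the usual nonstationary linearization.

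**Lemma 3.1.** *For a.e. $y$ there is a continuous map $L_y:S(y)\to E^\lambda(y)$, not identically zero, such that*
$$|v_n-Df_y^{-n}L_y(z)|+|v_n|^2\le e^{-(\lambda+c)n}\qquad(z\in S(y),\ n\ge n_0(y)).\tag{3.1}$$
*Moreover, $L_{fy}(fz)=Df_yL_y(z)$ whenever $fz\in S(fy)$.*

*Proof.* Write $v_n=\sum_\chi Df_y^{-n}a_n^\chi$ with $a_n^\chi\in E^\chi(y)$. We have $|v_n|\le e^{-\lambda n+o(n)}$ and $v_{n+1}=Df^{-1}v_n+O(|v_n|^{1+\alpha})$. By Oseledets' theorem, uniformly in $z$,
$$|a_n^\chi|\le e^{(\chi-\lambda)n+o(n)},\qquad |a_{n+1}^\chi-a_n^\chi|\le e^{(\chi-(1+\alpha)\lambda)n+o(n)}.$$
There are three cases.

- If $\chi<\lambda$, then $a_n^\chi\to0$. Summing the increments from $n$ to infinity gives $|Df^{-n}a_n^\chi|\le e^{-(1+\alpha)\lambda n+o(n)}$.
- If $\chi=\lambda$, then $a_n^\lambda$ converges uniformly, with error $e^{-\alpha\lambda n+o(n)}$. Call the limit $L_y(z)$.
- If $\chi>\lambda$, summing the increments up to $n$ gives $|Df^{-n}a_n^\chi|\le e^{-\min\{\chi,(1+\alpha)\lambda\}n+o(n)}$.

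This proves (3.1). If $L_y$ vanished identically, (3.1) would contradict the definition of $\lambda$. Equivariance follows directly from the definition of $a_n^\lambda$. ∎

Put $V(y)=\operatorname{span}L_y(S(y))\ne\{0\}$. This is the range of $\int L_y\otimes L_y\,d\mu_y$, so it is measurable. We have $V(fy)\subset Df_yV(y)$. By ergodicity $\dim V$ is constant, and hence $V(fy)=Df_yV(y)$.

The form $\psi\mapsto\int(\psi\circ L_y)^2d\mu_y$ is positive definite on $V(y)^*$, and $L_y$ is bounded. So for some $\eta=\eta(y)>0$,
$$\mu_y\{|\psi\circ L_y|\ge2\eta\|\psi\|\}\ge2\eta\qquad\text{for all }\psi\in V(y)^*.$$
Since $L_y$ is uniformly continuous, for large $q$ the atoms of $\xi_q$ on which it oscillates by more than $\eta$ have total $\mu_y$-measure at most $\eta$. We can therefore fix $\eta$, $q$ and a set $G$ of positive measure on which $n_0$ is bounded and the following holds.

**(NC)** For $y\in G$ and $\psi\in V(y)^*$, the atoms of $\xi_q$ on which $|\psi\circ L_y|\ge\eta\|\psi\|$ holds $\mu_y$-a.e. have total $\mu_y$-measure at least $\eta$.

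### 3.2. Transverse hypersurfaces

By Lusin's and Egorov's theorems, there are compact sets $\Lambda$ of measure arbitrarily close to one on which $V$ is continuous and the limits
$$\frac1n\log\|Df^n|_{E^\lambda}\|\to\lambda,\qquad\frac1n\sum_{i<n}\mathbf 1_G\circ f^i\to\mu(G)$$
are uniform. Fix such a set.

**Lemma 3.2.** *There are $K\ge1$ and $0<\gamma\le1$, independent of $\Lambda$, with the following property. Given $A$, for all sufficiently small $t$ and all $\Phi:M\to\mathbb R$ with $\|\Phi\|_{C^2}\le A$, the set*
$$Z=\{y\in\Lambda:|\Phi(y)|\le t^K,\ \|d_y\Phi|_{V(y)}\|\ge t\}$$
*has measure at most $t^\gamma$.*

*Proof.* Put $N=\lceil4c^{-1}\log(1/t)\rceil$ and $K=9(\lambda+c)/c$. For small $t$ and $N\le n<2N$, we have $t\ge e^{-cn/4}$ and $t^K\le e^{-(\lambda+c)n}$.

Suppose $y\in Z$ and $y'=f^ny\in G$, with $n$ in this range. Let $\psi=d_y\Phi\circ Df^{-n}|_{V(y')}$. Since $V(y')=Df^nV(y)$,
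$$\|\psi\|\ge te^{-(\lambda+c/2)n}\ge e^{-(\lambda+3c/4)n}.$$
By (3.1) at $y'$ and Taylor's formula, every $z\in S(y')$ satisfies
$$|\Phi(f^{-n}z)-\Phi(y)-\psi(L_{y'}(z))|\le Ae^{-(\lambda+c)n}.$$
So if $|\psi(L_{y'}(z))|\ge\eta\|\psi\|$, then
$$|\Phi(f^{-n}z)|\ge\eta e^{-(\lambda+3c/4)n}-(A+1)e^{-(\lambda+c)n}>t^K,$$
and $f^{-n}z\notin Z$.

Define $Z_n=\{\mu(Z\mid\xi_n)>0\}$, which contains $Z$ modulo a null set, and put $g_n=\mu(Z_{n+q}\mid\xi_n)$. The preceding paragraph and (NC) show that $g_n(y)\le1-\eta$ for a.e. $y\in Z$ with $f^ny\in G$.

The function $F_n=\mathbf 1_{Z_{n+q}}/g_n$, with $0/0=0$, is $\xi_{n+q}$-measurable. Its conditional mean given $\xi_n$ is at most one. Successive conditioning gives, for each residue $i$ modulo $q$,
$$\int\prod_{N\le n<2N,\ n\equiv i}F_n\,d\mu\le1.$$
On $Z$ each factor is at least one, and it is at least $(1-\eta)^{-1}$ when $f^ny\in G$. For each $y\in\Lambda$, some residue class contains at least $\mu(G)N/(2q)$ such times. Hence $\mu(Z)\le q(1-\eta)^{\mu(G)N/(2q)}$. This is at most $t^\gamma$ for a suitable $\gamma$ and small $t$. ∎

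### 3.3. Spheres

Let $\phi$ be a smooth function on $M\times M$ equal to $d(p,y)^2/2$ near the diagonal. Choose unit vectors $v(y)\in V(y)$ measurably, and put $\Psi_y(p)=\partial_y\phi(p,y)\,v(y)$. The functions $\Psi_y$ are bounded in $C^2$.

Near the diagonal, $\Psi_y(p)=-\langle\exp_y^{-1}p,v(y)\rangle$. By continuity of $V$ on $\Lambda$, there is a small $r_0\in(0,1)$ such that $\|d_p\Psi_y|_{V(p)}\|\ge1/2$ whenever $p,y\in\Lambda$ and $d(p,y)\le r_0$. Let
$$N_t(p)=\{y\in\Lambda\cap B(p,r_0):|\Psi_y(p)|\le t^K\}.$$
Apply Lemma 3.2 to each $\Psi_y$. Fubini's theorem gives $\int_\Lambda\mu(N_t(p))\,d\mu(p)\le t^\gamma$. Now use Markov's inequality and the Borel–Cantelli lemma along $t=2^{-j}$. For a.e. $p\in\Lambda$, we obtain $\mu(N_t(p))\le t^{\gamma/2}$ for all small $t$.

Fix such a $p$ that is also a density point of $\Lambda$. Put $\kappa=2K^2(\dim M+1)/\gamma$. For small $r$, define $t$ by $t^{K^2}=r^\kappa$, and let
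$$\mathcal R=\{y:|d(p,y)-r|\le r^\kappa\},\qquad\Phi=\phi(p,\cdot)-r^2/2.$$
On $(\mathcal R\cap\Lambda)\setminus N_t(p)$ we have $|\Phi|\le t^{K^2}$ and $\|d\Phi|_V\|\ge t^K$. Lemma 3.2, with $t^K$ in place of $t$, gives
$$\mu(\mathcal R\cap\Lambda)\le t^{\gamma/2}+t^{K\gamma}\le2r^{\dim M+1}=o(m_p(r)).$$
Since $p$ is a density point, $\mu(\mathcal R\setminus\Lambda)=o(m_p(r+r^\kappa))$. This proves (G) almost everywhere on $\Lambda$. As $\kappa$ does not depend on $\Lambda$, Theorem C follows. ∎

## 4. A weak-type inequality for nested balls

Kolmogorov's strong law rests on the bound $\sum_j\mathbb P(|Y|>\lambda j)\le\mathbb E|Y|/\lambda$. We prove an analogue for shrinking balls, using a selection argument of Besicovitch type. It will control long excursions using only their mean length.

Choose $r_*$ below the injectivity radius so that each $\exp_y$ is $2$-Lipschitz on the ball of radius $r_*$.

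**Proposition 4.1.** *Let $r_*\ge s_1\ge s_2\ge\cdots>0$ and $w_i>0$. Put $H_i(p)=\sum_{l\le i}w_lm_p(s_l)$. For every finite Borel measure $\nu$ and every $\lambda>0$,*
$$\sum_iw_i\,\mu\{p:\nu(B(p,s_i))>\lambda H_i(p)\}\le\frac{5^{\dim M}}\lambda\,\nu(M).\tag{4.1}$$
*Consequently,*
$$\int\sum_iw_i\min\Big\{1,\frac{\nu(B(p,s_i))^2}{H_i(p)^2}\Big\}\,d\mu(p)\le2\cdot5^{\dim M}\nu(M).\tag{4.2}$$

*Proof.* Let $U_i$ be the $i$-th set in (4.1), and fix $I$. We select centres in stages $i=I,I-1,\dots,1$, so that the smallest balls come first. At stage $i$, keep adding points of $U_i$ at distance greater than $s_i$ from all points already selected, for as long as possible. Each stage ends, by compactness.

Let $i(q)$ be the stage at which $q$ was selected. Then $U_i\subset\bigcup_{i(q)\ge i}B(q,s_i)$. Therefore
$$\sum_{i\le I}w_i\mu(U_i)\le\sum_qH_{i(q)}(q)\le\frac1\lambda\sum_q\nu(B(q,s_{i(q)})).$$

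It remains to bound the overlap of the balls on the right. The distance between two centres exceeds both radii. Suppose two of the balls contain $y$. Write their centres as $\exp_yv$ and $\exp_yv'$, with $|v|\le|v'|\le r_*$. Then $v\ne0$, and
$$|v'|<d(\exp_yv,\exp_yv')\le2|v|\,\Big|\frac v{|v|}-\frac{v'}{|v'|}\Big|+|v'|-|v|.$$
So the two unit vectors are more than $1/2$ apart. At most $5^{\dim M}$ unit vectors can be pairwise so separated. This proves (4.1).

For (4.2), use $\min\{1,u^2\}=\int_0^12\lambda\mathbf 1_{u>\lambda}\,d\lambda$. ∎

## 5. Proof of Theorem D

Choose a point in each cylinder over $[-k,k]$ of positive measure. Let $\omega^{(k)}$ be the point chosen in the cylinder of $\omega$. By (T2), replacing $\nu_\omega$ by $\nu_{\omega^{(k)}}$ moves each atom by at most $C_0\theta^k$.

By (T1) and (T3), $\mu$ is ergodic. By (G), it has no atoms. Hence the points $f^nX(\omega)$, $n\ge0$, are almost surely distinct. Write $W_{p,r}(\omega)=\nu_\omega(B(p,r))$, so that $\mathbb EW_{p,r}=\bar\tau m_p(r)$.

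### 5.1. Clusters and variance

**Lemma 5.1.** *For $\mu$-a.e. $p$, as $r\to0$, the variable $W=W_{p,r}$ satisfies*
$$\mathbb E[W\mathbf 1_{W\ge2}]=o(m_p(r)),\qquad\sum_{1\le n\le\log^2r}\mathbb E[W\cdot W\circ\sigma^n]=o(m_p(r)).$$

*Proof.* Let $C_t$ be the event that two atoms of $\nu_\omega$ lie within distance $t$. The measures $\mathbb E[\mathbf 1_{C_t}\nu_\omega]\le\bar\tau\mu$ decrease to zero as $t\downarrow0$. If $2r\le t$, then $\{W\ge2\}\subset C_t$. So the first assertion follows from (D).

For the second, let $F=\{p:m_p(r)\le jr^{1/j}\text{ for all }r>0\}$. As $j\in\mathbb N$ varies, these sets cover almost every point. Fix $j$, put $\rho_n=e^{-\sqrt n}$, and define measures $\zeta_t\ll\mu$ by
$$\zeta_t(A)=\sum_{n\ge1}\mathbb E\int_A\mathbf 1_{d(y,F)\le\rho_n}\;\nu_{\sigma^n\omega}\big(B(y,\min\{2\rho_n,t\})\big)\,d\nu_\omega(y).$$

To bound the $n$-th term of $\zeta_t(M)$, put $k=\lfloor(n-1)/2\rfloor$ and $\varepsilon=C_0\theta^k$. Replace $\omega$ and $\sigma^n\omega$ by $\omega^{(k)}$ and $(\sigma^n\omega)^{(k)}$. These depend on disjoint windows. By (T3), their joint law is at most $1+C_0$ times the product of their laws. Undo the replacement under the product law. The term is then at most
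$$(1+C_0)\bar\tau^2\,(\mu\times\mu)\{(y,z):d(y,F)\le\rho_n+2\varepsilon,\ d(y,z)\le2\rho_n+4\varepsilon\}.$$
By the definition of $F$, this is at most $(1+C_0)\bar\tau^2j(4\rho_n+6\varepsilon)^{1/j}$, which is summable in $n$.

Since orbit points are distinct, dominated convergence gives $\zeta_t(M)\to0$ as $t\downarrow0$. If $n\le\log^2r$, then $r\le\rho_n$. So for $p\in F$ and $2r\le t$, the sum in the lemma is at most $\zeta_t(B(p,r))$. Apply (D). ∎

Call $p$ *regular* if it lies in the support of $\mu$ and satisfies (G) and Lemma 5.1. This notion does not depend on a schedule. At a regular point,
$$\mathbb E\min\{1,W_{p,r-r^\kappa}\}\sim\bar\tau m_p(r)\sim\mathbb EW_{p,r+r^\kappa}.\tag{5.1}$$

Let $k(r)$ be the least $k\ge1$ with $C_0\theta^k\le r^\kappa/4$, so that $k(r)\asymp|\log r|$. Let $p$ be regular and $r$ small, depending only on $p$. Suppose $U$ depends on the coordinates in $[-k(r),k(r)]$, and $0\le U\le W_{p,r+r^\kappa}$. Then, for every integer $w\ge1$,
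$$\operatorname{Var}\sum_{0\le j<w}U\circ\sigma^j\le w\big(\mathbb EU^2+m_p(r)\big).\tag{5.2}$$
Indeed, by Lemma 5.1 the covariances at lags $1\le n\le2k(r)$ sum to at most $o(m_p(r))$. By (T3), the others sum to $O((\mathbb EU)^2)=O(m_p(r)^2)$.

### 5.2. The strong law in excursion time

Fix $a>1$, and put $t_i=\lceil a^i\rceil$ and $w_i=t_{i+1}-t_i$. Let $s_i\downarrow0$ satisfy $\log(1/s_i)=O(i^2)$. All sums over blocks start at a sufficiently large deterministic index. Define
$$Y_i(p)=\sum_{t_i\le j<t_{i+1}}\nu_{\sigma^j\omega}(B(p,s_i)),\qquad H_i(p)=\sum_{l\le i}w_lm_p(s_l).$$
We consider two kinds of centre:

- a *fixed centre* $p$, outside a null set that may depend on $a$ and $(s_i)$;
- the *orbit centre* $p=f^{\min\{\ell,\tau(\omega)-1\}}X(\omega)$, for a fixed $\ell\ge0$.

**Proposition 5.2.** *For either kind of centre, the following holds almost surely. If $H_i(p)$ is bounded, then $Y_i(p)=0$ eventually. If $H_i(p)\to\infty$, then $\sum_{l\le i}Y_l(p)\sim\bar\tau H_i(p)$.*

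*Moreover, at every regular $p$ with $H_i(p)\to\infty$, we have $\liminf_i\sum_{l\le i}Y_l(p)/H_i(p)\ge\bar\tau$ almost surely.*

*Proof.* Put $\delta_i=s_i^\kappa$ and $k_i=k(s_i)=O(i^2)$.

*Step 1: the summability condition.* For deterministic $p$ and $A>0$, set
$$J_i(p,A)=w_i\,\mathbb E\min\{1,W_{p,s_i+\delta_i}^2/A^2\}.$$
Apply (4.2) to $\nu_\omega$ with radii $s_i+\delta_i$, and take expectations. The right side becomes $2\cdot5^{\dim M}\bar\tau<\infty$. By (G), enlarging the radii in this way changes $H_i(p)$ by a factor bounded in $i$. Therefore
$$\sum_iJ_i(p,H_i(p))<\infty\qquad\text{for }\mu\text{-a.e. }p.\tag{5.3}$$
The law of an orbit centre is at most $\bar\tau\mu$. So in both cases we may assume that $p$ is regular and satisfies (5.3).

*Step 2: adapted approximations.* Let $\mathcal G_i$ be generated by the coordinates $\le t_{i-1}$. For a fixed centre, put $p_i=p$. For an orbit centre, define $p_i$ by the formula for $p$, with $\omega^{(k_i)}$ in place of $\omega$. Then $d(p_i,p)\le\delta_i/4$. Both $p_i$ and
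$$A_i=1+\sum_{l\le i}w_lm_{p_l}(s_l)$$
are $\mathcal G_i$-measurable. By (G), $m_{p_i}(s_i)\sim m_p(s_i)$. So $A_i\sim H_i(p)$ whenever $H_i(p)\to\infty$.

For $q\in M$, put $U_{i,q}^\pm(\omega)=\nu_{\omega^{(k_i)}}(B(q,s_i\pm\delta_i/2))$. Whenever $d(q,p)\le\delta_i/4$,
$$W_{p,s_i-\delta_i}\le U_{i,q}^-\le W_{p,s_i}\le U_{i,q}^+\le W_{p,s_i+\delta_i}.\tag{5.4}$$
Define
$$Z_i^\pm=\sum_{t_i\le j<t_{i+1}}U_{i,p_i}^\pm(\sigma^j\omega),\qquad\bar Z_i^\pm=\sum_{t_i\le j<t_{i+1}}\min\{A_i,U_{i,p_i}^\pm(\sigma^j\omega)\}.$$
Then $Z_i^-\le Y_i(p)\le Z_i^+$. We fix a sign and omit it.

*Step 3: conditional estimates.* The variables $Z_i$ and $\bar Z_i$ are functions of $(p_i,A_i)$ and the coordinates in $[t_i-k_i,t_{i+1}+k_i]$. In particular, they are $\mathcal G_{i+3}$-measurable. By (T3), the conditional law of these coordinates given $\mathcal G_i$ has density $1+O(\theta^{w_{i-1}-k_i})=1+o(1)$ relative to their unconditional law.

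We may therefore freeze $(p_i,A_i)$ and estimate under $\mathbb P$. The resulting bounds are deterministic functions of $(p_i,A_i)$. Through (5.4), they can be estimated using any point within $\delta_i/4$ of $p_i$, and we use the actual centre $p$. By (5.1) and (5.2), almost surely, for large $i$,
$$\begin{aligned}
\mathbb P(Z_i>0\mid\mathcal G_i)&\le2\bar\tau w_im_p(s_i),\\
\mathbb P(Z_i\ne\bar Z_i\mid\mathcal G_i)&\le2J_i(p,A_i),\\
\mathbb E(\bar Z_i\mid\mathcal G_i)&=(1+o(1))\,\bar\tau w_im_p(s_i),\\
A_i^{-2}\operatorname{Var}(\bar Z_i\mid\mathcal G_i)&\le2J_i(p,A_i)+2w_im_p(s_i)/A_i^2 .
\end{aligned}\tag{5.5}$$

*Step 4: conclusion.* We apply Lévy's conditional Borel–Cantelli lemma and the martingale convergence theorem along each residue class of $i$ modulo $3$.

If $H_i(p)$ is bounded, the first line of (5.5) is summable. Hence $Z_i^+=0$ eventually.

Suppose $H_i(p)\to\infty$. The second and fourth lines are summable, by (5.3) and because $\sum_i(H_i-H_{i-1})/H_i^2<\infty$. So $Z_i=\bar Z_i$ eventually. A square-integrable martingale converges almost surely on the event that its conditional variances have finite sum. Hence
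$$\sum_iA_i^{-1}\big(\bar Z_i-\mathbb E(\bar Z_i\mid\mathcal G_i)\big)$$
converges. Kronecker's lemma and the third line of (5.5) give $\sum_{l\le i}Z_l\sim\bar\tau H_i(p)$, for both signs.

For the last assertion, fix a regular $p$ and truncate $U_{i,p}^-$ at $1$ instead of $A_i$. The third line of (5.5) still holds, by (5.1). The right side of the fourth becomes $O(w_im_p(s_i)/A_i^2)$, so (5.3) is not needed. The truncated sums are thus asymptotic to $\bar\tau H_i(p)$, and they are at most $\sum_{l\le i}Y_l(p)$. ∎

### 5.3. Parts 1–3

By (T1), it suffices to consider $x=f^\ell X(\omega)$ for a.e. $\omega$ and all $0\le\ell<\tau(\omega)$. The centre $p$ is either fixed or equal to $x$. For $j\ge1$, the atoms of $\nu_{\sigma^j\omega}$ are the points $f^nx$ with $T_j\le n<T_{j+1}$, where
$$T_j=\sum_{0\le i<j}\tau(\sigma^i\omega)-\ell\sim\bar\tau j.$$

First suppose that $r_n\ge u_n:=e^{-\log^2n}$ for all $n$. Put $n_i=\lceil\bar\tau t_i\rceil$. Eventually $n_{i-1}\le T_{t_i}<T_{t_{i+1}}\le n_{i+2}$. Use the radii $s_i'=r_{n_{i+2}}$ and $s_i''=r_{n_{i-1}}$ in §5.2, and mark the corresponding sums with primes. For $n_I\le N<n_{I+1}$, monotonicity of the schedule gives
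$$\sum_{i\le I-2}Y_i'(p)-O(1)\le S_N(p,x)\le\sum_{i\le I+1}Y_i''(p)+O(1).$$
We have $\bar\tau w_i\sim a^{-2}(n_{i+3}-n_{i+2})\sim a^2(n_{i-1}-n_{i-2})$. So monotonicity also gives
$$a^{-3}E_N(p)-O(1)\le\bar\tau H_{I-2}'(p)\le\bar\tau H_{I+1}''(p)\le a^3E_N(p)+O(1).$$
By Proposition 5.2, $S_N$ is bounded when $E_N$ is bounded. Otherwise all limit points of $S_N/E_N$ lie in $[a^{-3},a^3]$. Let $a\downarrow1$ along a sequence.

For a general schedule, apply this result to $(u_n)$ and to $(\max\{r_n,u_n\})$. By (G), $\sum m_p(u_n)<\infty$. So replacing $r_n$ by $\max\{r_n,u_n\}$ changes both $S_N$ and $E_N$ by a bounded amount. This proves parts 1 and 2.

Now fix any regular $p$ and any schedule with $E_N(p)\to\infty$. The same replacement is harmless, by the first Borel–Cantelli lemma. The last assertion of Proposition 5.2 gives $\liminf S_N/E_N\ge1$ almost surely. Since $\int S_N(p,x)\,d\mu(x)=E_N(p)$, Fatou's lemma forces equality. This proves part 3.

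### 5.4. Part 4

Fix a regular $p$ and $T>0$. Put $m=m_p(r)$, $k=k(r)$ and
$$I_j=\min\{1,\nu_{(\sigma^j\omega)^{(k)}}(B(p,r))\}.$$
Both $I_0$ and $W_{p,r}$ lie between $\min\{1,W_{p,r-r^\kappa}\}$ and $W_{p,r+r^\kappa}$. By (5.1), $\mathbb EI_0\sim\bar\tau m$ and $\mathbb E|W_{p,r}-I_0|=o(m)$. So, with probability tending to one, $W_{p,r}\circ\sigma^j=I_j$ for all $0\le j\le T/m$.

We apply the Chen–Stein bound [AGG, Theorem 2] on this index range. It says that the total variation distance between $(I_j)$ and independent Poisson variables with the same means is at most $4(b_1+b_2+b_3)$, where
$$b_1=\sum_{|j-j'|\le3k}\mathbb EI_j\,\mathbb EI_{j'},\qquad b_2=\sum_{0<|j-j'|\le3k}\mathbb E[I_jI_{j'}],$$
$$b_3=\sum_j\mathbb E\big|\mathbb E(I_j\mid I_{j'}:|j'-j|>3k)-\mathbb EI_j\big|.$$
Here $b_1=O(km)\to0$ by (G), and $b_2\to0$ by Lemma 5.1. Applying (T3) on both sides of the window $[j-k,j+k]$ gives $b_3=O(\theta^k)$. Thus $\sum_jI_j\delta_{j\bar\tau m}$ converges under $\mathbb P$ to the Poisson process of rate one.

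To sample $x$ from $\mu$, sample $\omega$ from $\tau\mathbb P/\bar\tau$ and choose $0\le\ell<\tau(\omega)$ uniformly. Events whose $\mathbb P$-probability tends to zero remain negligible under this law. In particular, we may discard the indices $j\le2k$. The remaining $I_j$ depend on coordinates $>k$, whose law changes by $O(\theta^k)$ in total variation.

Finally, $m\max_{1\le j\le T/m+1}|T_j-\bar\tau j|\to0$ almost surely. So replacing $j\bar\tau m$ by the rescaled time of the actual visit does not change the limit. As $T$ is arbitrary, Theorem D is proved. ∎

## 6. Proof of Theorem B and the Corollary

By Theorems C and D, it suffices to construct a tower model. We follow the lifting argument of [Sa1].

*Coding.* We use the coding theorem of Sarig [Sa2], extended to all dimensions by Ben Ovadia [BO]. It provides a countable Markov shift $\Sigma$ and a Hölder map $\pi:\Sigma\to M$ intertwining the shift with $f$, with the following properties.

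- The measure $\mu$ is the projection of an ergodic measure $\hat\mu$.
- Projection preserves the entropy of every invariant probability.
- There is an invariant splitting $T_{\pi(u)}M=E^s(u)\oplus E^u(u)$, Hölder in $u\in\Sigma$. Vectors in $E^s$ contract exponentially in forward time, and vectors in $E^u$ do so in backward time.

If $\mu$ is an equilibrium state of a Hölder function $\varphi$, then $\hat\mu$ is an equilibrium state of $\varphi\circ\pi$. If $\mu$ is SRB, then $\hat\mu$ is an equilibrium state of $-\log|\det Df|_{E^u}|$, by Ruelle's inequality and the entropy formula [LS]. In both cases the potential on $\Sigma$ is bounded and Hölder, and has finite pressure.

Restrict to the transitive component carrying $\hat\mu$, and let $b$ be its period. On a cyclic class, the $b$-th power of the shift is a mixing Markov shift, and the restricted measure is again an equilibrium state [Sa1, §4]. By Sinai's lemma and the theorem of Buzzi and Sarig [BzS], in the form given in [Sa1, §3], its one-sided version has inverse Jacobian $e^{\varphi^*}$ with
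$$\operatorname{var}_n\varphi^*\le C\vartheta^n\quad(n\ge2)\tag{6.1}$$
for some $\vartheta<1$. Here $\operatorname{var}_n$ is the maximal oscillation on cylinders of length $n$.

*The tower.* Choose a vertex of positive measure in this mixing shift, and let $\mathcal A$ be the set of first-return loops at that vertex. The induced system is the full shift on $\mathcal A^{\mathbb Z}$, with an invariant probability $\mathbb P$. Let $\tau(\omega)$ be $b$ times the length of $\omega_0$. Let $X(\omega)$ be the image under $\pi$ of the concatenated loops.

Kac's formula gives (T1). Suppose $\omega$ and $\omega'$ agree on $[-k,k]$. Their concatenations, shifted by any $0\le\ell<\tau(\omega)$, still agree on $[-k,k]$. So Hölder continuity of $\pi$ gives (T2).

Summing (6.1) along a loop shows that the one-sided induced map is Gibbs–Markov with full branches. Its transfer operator $\mathcal L$ has a spectral gap on Lipschitz functions for the symbolic metric. Also, the functions $\mathcal L^n\mathbf 1_Q/\mathbb P(Q)$, over all $n$ and all $n$-cylinders $Q$, are bounded in the Lipschitz norm. Both facts are in [AD]. Hence
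$$\|\mathcal L^{n+g}\mathbf 1_Q-\mathbb P(Q)\|_\infty\le C\theta^g\,\mathbb P(Q)\qquad(g\ge0)$$
for some $\theta<1$. This gives (T3), and Theorem B follows. ∎

*Proof of the Corollary.* By Pesin [Pe], the set of points with nonzero exponents is, modulo a null set, a countable union of ergodic components of positive volume. Normalized volume on each component is a hyperbolic SRB measure of positive entropy. At a density point $x$ of a component, $m_x(r)\asymp r^{\dim M}$. Apply part 2 of Theorem B. ∎
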